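\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
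\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Car}{\mathsf{C}}

\begin{document}

\title[ACC for log canonical thresholds in positive characteristic]{ACC for log canonical thresholds on smooth varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14B05; Secondary 14G17, 13A18, 13A35, 14E30}
\keywords{log canonical thresholds, ascending chain condition, Abhyankar valuations, Cartier operator}

\begin{abstract}
We prove that the log canonical thresholds of ideals on smooth varieties of a fixed dimension in positive characteristic satisfy the ascending chain condition, and that all their limits are rational. The characteristic is allowed to vary. This is the positive characteristic case of Shokurov's ACC conjecture for ideals on smooth varieties. The same statements hold on log canonical local complete intersections, and more generally on log canonical varieties of bounded multiplicity with Cartier canonical divisor. We do not assume resolution of singularities. Instead, we use the Cartier operator to show that thresholds are computed by Abhyankar valuations of bounded complexity.
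\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a log canonical variety over an algebraically closed field, and let $\fa$ be a nonzero ideal sheaf vanishing at a closed point $x$. The \textsl{log canonical threshold} of $\fa$ at $x$ is
\[
\lct_x(X,\fa)=\inf_E\frac{A_X(E)}{\ord_E(\fa)},
\]
where $E$ runs over the prime divisors over $X$ whose center contains $x$, and $A_X(E)$ is the log discrepancy. Shokurov \cite{Sho92} conjectured that thresholds in a fixed dimension satisfy the ascending chain condition (ACC). In characteristic zero, de Fernex, Ein, and Musta\c{t}\u{a} proved this for smooth varieties and local complete intersections \cite{dFEM10}, building on \cite{dFM09,Kol08}, and then for bounded singularities \cite{dFEM11}. Hacon, McKernan, and Xu proved the general case \cite{HMX14}.\medskip

Already for smooth varieties, these proofs depend on characteristic zero at every stage. Log resolutions are used to show that the infimum is attained and is generically constant in families, and vanishing theorems are used to compare an ideal with its $\fm$-adic perturbations. In positive characteristic, log resolutions are not known to exist in dimension at least four, and the vanishing theorems are false.\medskip

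Our main result establishes the ACC in positive characteristic in all dimensions. For positive integers $n$ and $e$, denote by $\cT(n,e)$ the set of all numbers $\lct_x(X,\fa)$ such that $X$ is a normal log canonical variety of dimension $n$ over an algebraically closed field of positive characteristic, $K_X$ is Cartier, and $X$ has multiplicity at most $e$ at $x$. Neither the field nor its characteristic is fixed.

\begin{alphthm}\label{thm:acc}
The closure of $\cT(n,e)$ in $\RR$ consists of rational numbers and satisfies the ascending chain condition.
\end{alphthm}

The case $e=1$ is the case of smooth varieties. In particular, for each $n$ there is $\delta>0$ such that no hypersurface in a smooth $n$-fold, in any characteristic $p>0$, has threshold in $(1-\delta,1)$. For complete intersections, the bound on multiplicity is automatic.

\begin{alphcor}\label{cor:lci}
The log canonical thresholds of ideals on normal log canonical local complete intersections of dimension $n$, over all algebraically closed fields of positive characteristic, satisfy the ascending chain condition.
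\end{alphcor}

To our knowledge, the ACC in positive characteristic was previously available only in dimension at most three. It holds for surface pairs (see \cite[Theorem 6.1]{Das18}) and, by work of Birkar, for threefold pairs when $p>5$ \cite{Bir16}. Those results allow boundaries with coefficients in a DCC set and singularities of arbitrary index and multiplicity, which we do not treat. For smooth varieties, Zhu described thresholds in terms of jet schemes \cite{Zhu17}. Ishii proposed to compare them with thresholds in characteristic zero by lifting ideals \cite{Ish18}, and pursued this in low dimension \cite{Ish24,Ish25}. Musta\c{t}\u{a} observed that a solution of her lifting problem would imply that thresholds are rational \cite[Proposition 4.5]{Ish18}. Sato proved the ACC for $F$-pure thresholds, which are different invariants, on regular rings and complete intersections of fixed characteristic \cite{Sat19,Sat21}.\medskip

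We deduce Theorem \ref{thm:acc} from the following boundedness statement. Its constant does not depend on the ideal or on the characteristic.

\begin{alphthm}\label{thm:bounded}
There is a constant $C=C(n,e)$ with the following property. Let $(X,x,\fa)$ be as in the definition of $\cT(n,e)$. Suppose that $\fa\cO_{X,x}$ is $\fm_x$-primary and that $\lct_x(X,\fa)>0$. Then, after extending the ground field, $\lct_x(X,\fa)$ is computed by a real Abhyankar valuation $w$ centered at $x$ for which there are $z_1,\dots,z_n\in\cO_{X,x}$ with algebraically independent initial forms and
\[
w(z_i)\le C\cdot w(\fa)\qquad\text{for all }i.
\]
\end{alphthm}

\subsection*{Outline of proof}
Let $w$ be an Abhyankar valuation centered at $x$, and let $\Lambda$ be the fraction field of its graded ring. An Abhyankar valuation $u$ on $\Lambda$ is a direction in which $w$ can be moved, and the log discrepancy of $u$ controls the slope of the log discrepancy in that direction. We want to simplify $w$ by such moves without increasing its log discrepancy. There are two obstacles.
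\begin{itemize}
\item The graded ring need not be finitely generated, so the natural directions in which to move need not be Abhyankar.
\item The slopes in these directions are small, but they need not be nonpositive.
\end{itemize}
Suppose that the elements of degree less than $D$ in the graded ring have transcendence degree $r<n$, and that they include a transcendence basis $h$ whose degrees add up to $\varepsilon\ll D$. Let $F$ be the algebraic closure in $\Lambda$ of the field generated by $h$. We argue as follows.
\begin{enumerate}[label=(\Roman*)]
\item Using Lech's inequality and the Cartier operator, we bound the extension $\Lambda/F$ together with its canonical form (Lemma \ref{lem:fiber}).
\item Using the Cartier operator again, we construct a valuation on $\Lambda/F$ that lowers degrees and has slope $O(\varepsilon/D)$ (Lemma \ref{lem:descent}). We then approximate it by an Abhyankar valuation (Proposition \ref{prop:approx}).
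\item On a bounded extension, slopes can be rounded down to rational numbers with bounded denominator (Proposition \ref{prop:round}). Small slopes therefore become nonpositive. Theorem \ref{thm:bounded} follows by descending induction on $r$.
\item For a valuation computing the threshold, the same rounding shows that the threshold lies just \emph{above} a rational number with bounded denominator. This gives Theorem \ref{thm:acc}.
\end{enumerate}

Several of our tools come from earlier work. Our log discrepancy of an arbitrary valuation is a form of Temkin's K\"ahler seminorm \cite{Tem16}, and its relation to Frobenius is in the spirit of Canton \cite{Can17}. Lemma \ref{lem:generation} adapts the Frobenius proofs of global generation of adjoint bundles due to Smith and Keeler \cite{Smi97,Kee08}. Lemma \ref{lem:descent} combines the usual argument that Frobenius splittings extend to normalizations (see \cite[\S1.2]{BK05}) with Berkovich's construction of multiplicative seminorms \cite[Theorem 1.2.1]{Ber90}. Ultraproducts were first applied to thresholds by de Fernex and Musta\c{t}\u{a} \cite{dFM09}.

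\subsection*{Notation}
The letter $k$ denotes an algebraically closed field of characteristic $p>0$, and $q=p^\nu$. A \textsl{function field} is a finitely generated extension of $k$, and its \textsl{dimension} is its transcendence degree. Valuations are trivial on $k$ and take values in an ordered abelian group. They are \textsl{real} or \textsl{rational} if their values lie in $\RR$ or $\QQ$.

\section{Preliminaries}

Throughout this section, $L$ is a function field of dimension $m$.

\subsection{Abhyankar valuations}
For a valuation $v$ on $L$, we denote by $\gr_vL$ the associated graded ring, by $\Lambda_v$ its fraction field, and by $\bar f$ the initial form of $f\in L^\times$.

\begin{definition}
A tuple in $L^\times$ is \textsl{$v$-independent} if its initial forms are algebraically independent over $k$. Equivalently, the value of each polynomial in the tuple is the least value of its monomials. The valuation $v$ is \textsl{Abhyankar} if there is a $v$-independent $m$-tuple.
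\end{definition}

This is equivalent to equality in Abhyankar's inequality. The value group and the residue field $\kappa$ of an Abhyankar valuation are finitely generated \cite[Corollary 2.2]{KK05}. Thus $\gr_vL$ is a Laurent polynomial ring over $\kappa$, and $\Lambda_v$ is a function field of dimension $m$. Being Abhyankar is preserved by restriction to subfields, extension to finite extensions, and composition. Nontrivial rational Abhyankar valuations are divisorial.

\subsection{Log discrepancies and the Cartier operator}
Set $\Omega_L=\bigwedge^m\Omega^1_{L/k}$. For $g\in(L^\times)^m$, write $dg=dg_1\wedge\dots\wedge dg_m$ and $\dlog g=dg/(g_1\cdots g_m)$. This form is nonzero exactly when $g$ is a $p$-basis, or equivalently a separating transcendence basis. In that case $L=\bigoplus_{0\le\alpha_i<p}L^pg^\alpha$, and the derivation $\partial_i=g_i\,\partial/\partial g_i$ acts on $L^pg^\alpha$ as multiplication by $\alpha_i$. The \textsl{Cartier operator}
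\[
\Car\colon\Omega_L\longrightarrow\Omega_L,\qquad
\Car\Bigl(\sum_\alpha c_\alpha^pg^\alpha\dlog g\Bigr)=c_0\dlog g,
\]
does not depend on $g$. On a smooth affine variety it preserves regular forms, and $\Car^\nu$ generates the module of $q^{-1}$-linear endomorphisms of the canonical module \cite[\S1.3]{BK05}.

\begin{definition}
Let $0\ne\eta\in\Omega_L$. We set $\varphi_\eta(f)=\Car(f\eta)/\eta$. If $v$ is real or Abhyankar, its \textsl{log discrepancy} is
\[
A_\eta(v)=\sup_g\,v(\eta/\dlog g),
\]
where $g$ runs over the $p$-bases of $L$. If $v$ is Abhyankar, an $m$-tuple $g$ is \textsl{adapted} to $v$ if $\bar g$ is a $p$-basis of $\Lambda_v$.
\end{definition}

Note that $A_{f\eta}(v)=v(f)+A_\eta(v)$. Adapted tuples exist because $\gr_vL$ is a Laurent polynomial ring over $\kappa$.

\begin{lemma}\label{lem:adapted}
Let $v$ be Abhyankar.
\begin{enumerate}[label=$(\roman*)$]
\item The supremum defining $A_\eta(v)$ is attained, and it is attained exactly at the adapted tuples. For a prime divisor $E$ we have $A_\eta(\ord_E)=\ord_E(\eta)+1$.
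\item For $g$ adapted, the form $\bar\eta=\overline{(\eta/\dlog g)}\,\dlog\bar g\in\Omega_{\Lambda_v}$ does not depend on $g$.
\item We have $p\,A_{\Car(f\eta)}(v)\ge A_{f\eta}(v)$. If equality holds, then $\varphi_{\bar\eta}(\bar f)=\overline{\varphi_\eta(f)}$. Otherwise $\varphi_{\bar\eta}(\bar f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be adapted. The initial forms of the terms of a sum $\sum c_\alpha^pg^\alpha$ cannot cancel. Hence $g$ is a $p$-basis, and the decomposition $L=\bigoplus L^pg^\alpha$ induces the corresponding decomposition of $\gr_vL$. In particular $v(\partial_if)\ge v(f)$, and $\partial_i$ induces $\bar g_i\,\partial/\partial\bar g_i$. For any tuple $g'$, the ratio $\dlog g'/\dlog g=\det(\partial_ig'_j/g'_j)$ therefore has nonnegative value, and its residue is $\dlog\bar g'/\dlog\bar g$. This gives $(i)$ and $(ii)$. For the divisorial formula, take $g$ to consist of a uniformizer and lifts of a $p$-basis of $k(E)$. Part $(iii)$ follows by taking the component with $\alpha=0$.
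\end{proof}

\subsection{Moving valuations}
The only form of resolution we need is the theorem of Knaf and Kuhlmann \cite[Theorem 1.1]{KK05}. It says that, given an Abhyankar valuation $v$ and a finite subset of its valuation ring, $v$ dominates the local ring $\cO$ of a smooth point on a model of $L$ such that $\dim\cO$ is the rational rank of $v$ and each given element is a unit times a monomial in a fixed regular system of parameters.

\begin{lemma}\label{lem:monomial}
Let $v$ be Abhyankar with value group $\Gamma$, and let $S\subseteq L^\times$ be finite. There is a finite set $P$ of positive elements of $\Gamma$ with the following property. For every homomorphism $\ell\colon\Gamma\to\RR$ that is positive on $P$, there is an Abhyankar valuation $v_\ell$ with values in $\ell(\Gamma)$ such that
\[
v_\ell=\ell\circ v\ \text{ on }S,\qquad A_\eta(v_\ell)=\ell\bigl(A_\eta(v)\bigr),
\]
and every $v$-independent tuple in $S$ is $v_\ell$-independent.
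\end{lemma}

\begin{proof}
Enlarge $S$ so that it contains an adapted tuple $g$, the element $\eta/\dlog g$, and lifts of generators of $\Gamma$ and of $\kappa$. Apply the theorem above to those $f^{\pm1}$, $f\in S$, that have nonnegative value. The values of the parameters $a_i$ form a basis $P$ of $\Gamma$, and $\cO$ has residue field $\kappa$. Let $v_\ell$ be the monomial valuation with weights $\ell(v(a_i))$. Both $\Lambda_v$ and $\Lambda_{v_\ell}$ are the rational function field $\kappa(\bar a)$, and each element of $S$ has the same initial form for both valuations.
\end{proof}

Any finite set of positive elements of $\Gamma$ is sent to positive numbers by some $\ell\colon\Gamma\to\QQ$. We can therefore replace $v$ by a rational valuation while preserving finitely many rational linear equalities and inequalities among its values and its log discrepancy.

\begin{lemma}\label{lem:move}
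Let $w$ be a real Abhyankar valuation on $L$, let $u$ be a real Abhyankar valuation on $\Lambda_w$, and let $S\subseteq L^\times$ be finite. For all small $t>0$, there is a real Abhyankar valuation $w_t$ on $L$ such that
\[
w_t(f)=w(f)+t\,u(\bar f)\ \text{ for }f\in S,\qquad
A_\eta(w_t)\le A_\eta(w)+t\,A_{\bar\eta}(u).
\]
Every $w$-independent tuple in $S$ whose initial forms are $u$-independent is $w_t$-independent.
\end{lemma}

\begin{proof}
The rule $v(f)=(w(f),u(\bar f))$ defines a valuation with values in $\RR^2$, ordered lexicographically. It is the composite of $w$ with the restriction of $u$ to the residue field of $w$, so it is Abhyankar. The tuples in the last assertion are $v$-independent. By Lemma \ref{lem:adapted}, a tuple $g$ adapted to $v$ is adapted to $w$, and hence
\[
A_\eta(v)=\bigl(A_\eta(w),\,u(\bar\eta/\dlog\bar g)\bigr).
\]
The second entry is at most $A_{\bar\eta}(u)$. Now apply Lemma \ref{lem:monomial} with $\ell(a,b)=a+tb$.
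\end{proof}

\section{Approximating valuations}

In this section we approximate a real valuation by Abhyankar valuations while controlling the log discrepancy. Without that control, this follows from a theorem of Bieri and Groves \cite[Theorem A]{BG84}: if $S$ is a finite set generating $L$ over a subfield $L_0$, then the restrictions to $S$ of the real valuations trivial on $L_0$ form a rational polyhedral set of pure dimension $\operatorname{trdeg}_{L_0}L$. The points of maximal rational rank are dense in this set, and they come from Abhyankar valuations.

\begin{proposition}\label{prop:approx}
Let $u$ be a real valuation on a function field $L$ with $A_\eta(u)<\infty$. Suppose $u$ is trivial on $k(h)$, where $h$ is an algebraically independent tuple. For every finite $S\subseteq L^\times$ and every $\delta>0$, there is a real Abhyankar valuation $u'$ that is trivial on $k(h)$ and satisfies
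\[
|u'-u|<\delta\ \text{ on }S,\qquad A_\eta(u')<A_\eta(u)+\delta.
\]
\end{proposition}

\begin{proof}
Let $m=\dim L$. Fix a small $\epsilon>0$, set $\theta=2mp\epsilon$, and choose a $p$-basis $g$ with $u(\eta/\dlog g)>A_\eta(u)-\epsilon$. Since $L/k(g)$ is finite and separable, there is a unique $k$-algebra map
\[
T\colon L\longrightarrow L[[s_1,\dots,s_m]],\qquad Tg_i=g_i(1+s_i),
\]
that is the identity modulo $(s)$. For a real valuation $v$ on $L$, let $\mathcal R_v$ be the ring of series $\sum a_\beta s^\beta\in L[[s]]$ with $v(a_\beta)+\theta|\beta|\to\infty$. It carries the Gauss valuation $\tilde v=\min_\beta\,(v(a_\beta)+\theta|\beta|)$. For $f\in L^\times$, consider the condition
\begin{equation}\label{eq:taylor}
Tf\in\mathcal R_v\qquad\text{and}\qquad\tilde v(Tf-f)>v(f).
\end{equation}

\step{1}{Condition \eqref{eq:taylor} holds for $v=u$ and every $f\in L^\times$.}
Replacing $g_i$ by $f$ multiplies $\dlog g$ by $\partial_if/f$. Our choice of $g$ thus gives $u(\partial_if)\ge u(f)-\epsilon$. The projection onto $L^pg^\alpha$ is $\prod_i\bigl(1-(\partial_i-\alpha_i)^{p-1}\bigr)$, so it lowers $u$ by at most $m(p-1)\epsilon$. By iteration, the terms of the expansion $f=\sum_{0\le\alpha_i<q}c_\alpha^qg^\alpha$ satisfy
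\[
u(c_\alpha^qg^\alpha)\ge u(f)-m(q-1)\epsilon.
\]
If all $\beta_i<q$, the coefficient of $s^\beta$ in $Tf$ is $\sum_\alpha\binom\alpha\beta c_\alpha^qg^\alpha$. For $\beta\ne0$ we can choose such a $q$ with $q\le p|\beta|$. The coefficient then has value at least $u(f)-\theta|\beta|/2$, as required.

\step{2}{For each $f$, condition \eqref{eq:taylor} holds for all $v$ that are close enough to $u$ on a suitable finite set.}
Let $P\in k[g][Y]$ be irreducible with $P(f)=0$. Then $d=P'(f)\ne0$. Let $P^T$ be obtained by applying $T$ to the coefficients of $P$. For a truncation $y\in L[s]$ of $Tf$, write
\[
Z-P^T(y+Z)/d=\sum_{j\ge0}a_jZ^j,\qquad a_j\in L[s],\quad a_0,a_1\in(s).
\]
As $y\to Tf$ in $\mathcal R_u$, all $a_j$ converge. Moreover $a_0\to0$ and $a_1\to1-Td/d$, and the latter has positive value by Step 1. We can therefore choose first a number $B$ and then $y$ so that the inequalities
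\[
B>v(f),\qquad\tilde v(y-f)>v(f),\qquad\tilde v(a_j)>(1-j)B\ \text{ for all }j
\]
hold for $v=u$. They involve finitely many elements of $L$, so they persist for nearby $v$. For such $v$, the map $Z\mapsto\sum a_jZ^j$ is a contraction of $\{Z\in(s)L[s]:\tilde v(Z)\ge B\}$, both for $\tilde v$ and $(s)$-adically. The iterates of $0$ converge $(s)$-adically to the fixed point $Tf-y$. Since they are also $\tilde v$-Cauchy, we get $Tf-y\in\mathcal R_v$ and $\tilde v(Tf-y)\ge B$.

\step{3}{Conclusion of proof.}
Enlarge $S$ so that it generates $L$ and contains $h$ and $\eta/\dlog g$. By Step 2 and the Bieri--Groves theorem, there is a real Abhyankar valuation $v$, trivial on $k(h)$ and within $\epsilon$ of $u$ on $S$, that satisfies \eqref{eq:taylor} for all $f\in S$. Then $T(L)$ lies in the fraction field of $\mathcal R_v$, and we set $u'=\tilde v\circ T$.

The valuation $\tilde v$ is Abhyankar on $L(s)$, and $L(s)\,T(L)$ is finite over $L(s)$. Hence $u'$ is Abhyankar. By \eqref{eq:taylor}, it agrees with $v$ on $S$ and is trivial on $k(h)$. Finally, $T\circ\partial_i=(1+s_i)\frac{\partial}{\partial s_i}\circ T$, so $u'(\partial_if)\ge u'(f)-\theta$ for all $f$. Thus $u'(\dlog g'/\dlog g)\ge-m\theta$ for every $p$-basis $g'$, and
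\[
A_\eta(u')\le v(\eta/\dlog g)+m\theta\le A_\eta(u)+\epsilon+m\theta.\qedhere
\]
\end{proof}

\section{Rounding log discrepancies}

Our goal in this section is Proposition \ref{prop:round}. The field extensions that occur may be inseparable or wildly ramified, so we compute log discrepancies by duality.

\subsection{The trace map}
Let $L/E$ be a finite extension of function fields. Grothendieck duality for finite morphisms \cite[Chapter III]{Har66} provides a nonzero $E$-linear map $\Tr\colon\Omega_L\to\Omega_E$ with the following property. Let $v$ be a divisorial valuation on $E$ with valuation ring $\cO$, and let $\cO'$ be the integral closure of $\cO$ in $L$. Then $\xi\in\Omega_L$ is regular on $\cO'$ if and only if $\Tr(b\xi)$ is regular on $\cO$ for all $b\in\cO'$.

Denote by $u_i$ the extensions of $v$ to $L$, and set
\[
|f|_v=\min_iu_i(f),\qquad|\xi|_v=\min_iA_\xi(u_i).
\]
By Lemma \ref{lem:adapted}, $\xi$ is regular on $\cO'$ exactly when $|\xi|_v>0$.

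\begin{lemma}\label{lem:trace}
With notation as above, we have the following.
\begin{enumerate}[label=$(\roman*)$]
\item $A_{\Tr\xi}(v)\ge|\xi|_v$ for all $\xi$.
\item For each $f\in L^\times$ there is $\xi\ne0$ with $A_{\Tr(f\xi)}(v)\le|f|_v+|\xi|_v$.
\item $|\Car^\nu\xi|_v\ge|\xi|_v/q$, and every $\xi$ equals $\Car^\nu\xi'$ for some $\xi'$ with $|\xi'|_v=q|\xi|_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, we may assume $\Tr\xi\neq0$ and scale by $E^\times$ so that $A_{\Tr\xi}(v)=0$. Then $\xi$ is not regular. For $(ii)$, use weak approximation to choose $\xi_0$ with $|\xi_0|_v=-|f|_v$ and $|f\xi_0|_v=0$. Some $\Tr(bf\xi_0)$ with $b\in\cO'$ is not regular, and we take $\xi=b\xi_0$. The inequality in $(iii)$ is Lemma \ref{lem:adapted}$(iii)$. By weak approximation there is a tuple $g$ adapted to all $u_i$. If $\xi=f\dlog g$, take $\xi'=f^q\dlog g$.
\end{proof}

\subsection{The rounding theorem}

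\begin{definition}\label{def:filtered}
A \textsl{filtered extension of size $N$} consists of function fields $F\subseteq L$ with $s=\operatorname{trdeg}_FL\ge1$ and $\dim L\le N$, a nonzero form $\eta\in\Omega_L$, and an increasing family $(V_\tau)_{\tau\ge0}$ of $F$-subspaces of $L$, such that:
\begin{enumerate}[label=$(\alph*)$]
\item $1\in V_0$, $V_\sigma V_\tau\subseteq V_{\sigma+\tau}$, and $V_N$ generates the field $L$.
\item $\limsup_{\tau\to\infty}\tau^{-s}\dim_FV_\tau\le N$.
\item $\eta=dg/J$, where $J$ and the entries of $g$ lie in $V_N$.
\end{enumerate}
\end{definition}

Let $y$ be a transcendence basis of $L/F$ with $y_i\in V_{\tau_i}$. Choose a basis of $L/F(y)$ in $\bigcup_\tau V_\tau$ and count its products with monomials in $y$. By $(b)$, we obtain
\begin{equation}\label{eq:index}
[L:F(y)]\le s!\,N\,\tau_1\cdots\tau_s.
\end{equation}
For $a\in\QQ^s$, let $v_a$ be the monomial valuation on $F(y)$ that is trivial on $F$ and has $v_a(y_i)=a_i$. A valuation on $L$ is \textsl{monomial in $y$} if it extends some $v_a$.

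\begin{proposition}\label{prop:round}
For every $N$ there is a positive integer $M=M(N)$, independent of $k$ and $p$, with the following property. Consider a filtered extension of size $N$ and a transcendence basis $y$ of $L/F$ contained in $V_N$. If $u$ is monomial in $y$ and $u(y_1)=-1$, then there is a valuation $u'$ that is monomial in $y$ and satisfies
\[
u'(y_1)=-1,\qquad A_\eta(u')\le\frac{\lfloor M\,A_\eta(u)\rfloor}{M}.
\]
\end{proposition}

\begin{proof}
All bounds below depend only on $N$. Set $E=F(y)$ and $v=u|_E$. The degree $\delta=[L:E]$ is bounded by \eqref{eq:index}. Fix a $p$-basis $\zeta$ of $F$, and set
\[
\tr(\xi)=\Tr(\xi)/\dlog(\zeta,y)\in E.
\]
Since $(\zeta,y)$ is adapted to every $v_a$, we have $A_{\Tr\xi}(v_a)=v_a(\tr\xi)$. We write $v_\infty$ for $v_{(-1,\dots,-1)}$.

Call $f\in L$ \textsl{bounded} if it is a root of a nonzero polynomial in $F[y][Y]$ of bounded total degree. By taking resultants, a bounded number of field operations preserves boundedness. Call a form $\xi$ \textsl{regular} if $|\xi|_{\ord_P}>0$ for all irreducible $P\in F[y]$. Call $\xi$ \textsl{bounded} if $|\xi|_{v_\infty}$ is bounded below and $P\xi$ is regular for some nonzero $P\in F[y]$ of bounded degree.

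\step{1}{The extension $L/E$ has a bounded basis, $\eta$ is bounded, and $\tr(f\xi)$ is bounded whenever $f$ and $\xi$ are.}
Let $f\in V_\tau$ with $\tau$ bounded, and consider its irreducible equation in $F[y][Y]$. Its degree in $Y$ is at most $\delta$. If it involves $y_i$, its degree in $y_i$ is bounded by \eqref{eq:index}, applied with $f$ in place of $y_i$. Thus $f$ is bounded. Since $V_{\delta N}$ spans $L$ over $E$, there is a bounded basis.

If $f$ is bounded, then $|f|_{v_\infty}$ is bounded below, and $Pf$ is integral over $F[y]$ for some $P$ of bounded degree. Hence multiplication by $f$ preserves bounded forms. The identity $P^2df=P\,d(Pf)-Pf\,dP$ and the inequality $|\dlog g|_{v_\infty}\ge0$ show that $\eta=dg/J$ is bounded. The same identity shows that every form has a regular multiple by a nonzero element of $F[y]$.

If $P\xi$ is regular, then $\Tr(P\xi)=H\dlog\zeta\wedge dy$ with $H\in F[y]$. Lemma \ref{lem:trace}$(i)$ at $v_\infty$ gives $\deg H\le\deg P-|\xi|_{v_\infty}$. This proves the last assertion.

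\step{2}{The $E$-vector space $\Omega_L$ has a basis of bounded forms that is orthogonal for $|\cdot|_v$.}
The valuation $v$ is discrete and the balls for $|\cdot|_v$ are finitely generated over its valuation ring. Hence there is an orthogonal basis $\xi'_1,\dots,\xi'_\delta$. After scaling, we may assume the $\xi'_j$ are regular. The forms $\zeta^\beta y^\alpha\xi'_j$ with $0\le\alpha_i,\beta_i<q$ are an orthogonal basis of $\Omega_L$ over $E^q$. By Lemma \ref{lem:trace}$(iii)$, every $\xi$ is an $E$-linear combination of the forms
\begin{equation}\label{eq:forms}
\Car^\nu(\zeta^\beta y^\alpha\xi'_j)
\end{equation}
in which each term has norm at least $|\xi|_v$. The initial forms of \eqref{eq:forms} therefore span the associated graded module over the graded field $\gr_vE$. A subfamily whose initial forms are a basis is an orthogonal basis $\xi_1,\dots,\xi_\delta$ of $\Omega_L$.

By Lemma \ref{lem:trace}$(iii)$ again, the forms \eqref{eq:forms} are regular, and their norms at $v_\infty$ are at least $-s+|\xi'_j|_{v_\infty}/q$. For $q\gg0$ this exceeds $-s-1$, so the $\xi_j$ are bounded.

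\step{3}{There is a bounded $f\in L^\times$ with $v(\tr(f\eta))-|f|_v\le A_\eta(u)$.}
Let $f_1,\dots,f_\delta\in L$ be dual to the $\xi_j$ under the perfect pairing $(f,\xi)\mapsto\tr(f\xi)$. They are bounded by Step 1 and Cramer's rule. Orthogonality says that
\begin{equation}\label{eq:orth}
|\xi|_v=\min_j\bigl(v(\tr(f_j\xi))+|\xi_j|_v\bigr)
\end{equation}
for all $\xi$. Taking for $\xi$ the form attached to $f_j$ by Lemma \ref{lem:trace}$(ii)$, we get $|f_j|_v\ge-|\xi_j|_v$. Now let $f=f_j$, where $j$ attains the minimum in \eqref{eq:orth} for $\xi=\eta$. Then $v(\tr(f\eta))-|f|_v\le|\eta|_v\le A_\eta(u)$.

\step{4}{Conclusion of proof.}
Let $Y^d+c_1Y^{d-1}+\dots+c_d$ be the minimal polynomial of $f$ over $E$. On the hyperplane $a_1=-1$ in $\QQ^s$, consider
\[
\psi(a)=v_a(\tr(f\eta))-|f|_{v_a}=v_a(\tr(f\eta))-\min_i\frac{v_a(c_i)}{i}.
\]
The elements $\tr(f\eta)$ and $c_i$ are quotients of polynomials of bounded degree, and $\psi$ depends only on the monomials occurring in these polynomials. Thus $\psi$ belongs to a finite set of continuous rational piecewise affine functions that depends only on $N$. Each of these is unbounded below or attains a rational minimum. Let $M$ be a common denominator for the minima.

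By Step 3, there is a point $a$ with $\psi(a)\le\lfloor MA_\eta(u)\rfloor/M$. By Lemma \ref{lem:trace}$(i)$, some extension $u'$ of $v_a$ satisfies $u'(f)+A_\eta(u')\le v_a(\tr(f\eta))$. Hence $A_\eta(u')\le\psi(a)$.
\end{proof}

We also need a version for several functions.

\begin{corollary}\label{cor:round}
Consider a filtered extension of size $N$ and nonzero elements $b_1,\dots,b_l\in V_N$ with $l\le N$. Write $u(b)=\min_iu(b_i)$. Let $c'<c\le1$, and suppose that:
\begin{enumerate}[label=$(\alph*)$]
\item $A_\eta(u_0)\ge c\,u_0(b)$ for every rational Abhyankar valuation $u_0$ on $L$.
\item $A_\eta(u)<c'u(b)$ for some $u$ that is monomial in a transcendence basis $y\subseteq V_N$ of $L/F$.
\end{enumerate}
Then the interval $[c',c]$ meets $\frac1M\ZZ$, where $M=M(2N)$.
\end{corollary}

\begin{proof}
The two conditions force $u(b)<0$, so we may assume $u(b)=-1$. Adjoin variables $\lambda_1,\dots,\lambda_l$. The extension $F(\lambda)\subseteq L(\lambda)$, with the spaces $F(\lambda)V_\tau$ and the form $\eta'=\eta\wedge d\lambda$, has size $2N$. Give $u$ its Gauss extension with $u(\lambda_i)=0$. This does not change its log discrepancy.

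The element $y_0=\sum\lambda_ib_i$ has value $-1$, so its initial form is transcendental over $F(\lambda)$. After renumbering, $u$ is therefore monomial in $(y_0,y_2,\dots,y_s)$. Proposition \ref{prop:round} yields $\gamma\in\frac1M\ZZ$ with $\gamma>c'$ and a rational Abhyankar valuation $u'$, trivial on $F(\lambda)$, with $u'(y_0)=-1$ and $A_{\eta'}(u')\le-\gamma$.

Let $u_0=u'|_L$. Renumber the $b_i$ so that $u_0(b)=u_0(b_1)=-1-\Delta$, where $\Delta\ge0$. Let $g$ be adapted to $u_0$. Evaluating the definition of $A_{\eta'}(u')$ on the $p$-basis $(g,y_0,\lambda_2,\dots,\lambda_l)$ gives
\[
-\gamma\ge A_\eta(u_0)+u'(y_0/b_1)\ge-c(1+\Delta)+\Delta\ge-c.\qedhere
\]
\end{proof}

\section{Graded rings of valuations}

Let $X=\Spec R$ be a normal log canonical variety of dimension $n$ over an algebraically closed field $k_0$ of characteristic $p$. Let $x$ be a closed point of multiplicity at most $e$, and let $\omega$ be a generator of the canonical module. By normality, $\varphi_\omega(R)\subseteq R$, and $dg/\omega\in R$ for $g\in R^n$.

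Denote by $\cV$ the class of real Abhyankar valuations centered at $x$ on the varieties $X\otimes_{k_0}k$, where $k$ runs over the algebraically closed extensions of $k_0$. When discussing $w\in\cV$, we write $k$ for its ground field and $R$ for $R\otimes_{k_0}k$. We set $G=\gr_wR$ and $\Lambda=\Lambda_w$. The truncations $G_{\le\tau}$ are finite-dimensional. We abbreviate $A(w)=A_\omega(w)$, and $A(u)=A_{\bar\omega}(u)$ for valuations $u$ on $\Lambda$.

\subsection{Thresholds and generators}

\begin{lemma}\label{lem:lct}
For every nonzero ideal $\fa\subseteq\fm_x$, we have $\lct_x(X,\fa)=\inf_{w\in\cV}A(w)/w(\fa)$.
\end{lemma}

\begin{proof}
Restricting $w\in\cV$ to $k_0(X)$ does not increase its log discrepancy. By Proposition \ref{prop:approx} and Lemma \ref{lem:monomial}, we can approximate the restriction by divisorial valuations centered at $x$, with arbitrarily small increase in log discrepancy. This proves $\le$.

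Conversely, let $E$ be a divisor whose center $Z$ strictly contains $x$. Extend a divisorial valuation of $k_0(Z)$ centered at $x$ to a real Abhyankar valuation on $\Lambda_{\ord_E}$. Lemma \ref{lem:move} then moves $\ord_E$ into $\cV$, with arbitrarily small increase in the ratio.
\end{proof}

By Lemma \ref{lem:adapted}$(iii)$, the operator $\varphi=\varphi_{\bar\omega}$ preserves $G$. Its iterate $\varphi^\nu$ sends degree $\tau$ to degree
\begin{equation}\label{eq:degree}
\frac{\tau+A(w)}q-A(w).
\end{equation}

\begin{lemma}\label{lem:generation}
Let $w\in\cV$, and let $z$ be a $w$-independent $n$-tuple in $R$. Then $\Lambda$ is spanned over $k(\bar z)$ by the homogeneous elements of $G$ of degree at most $\sum_iw(z_i)-A(w)$. In particular, $A(w)\le\sum_iw(z_i)$.
\end{lemma}

\begin{proof}
Choose finitely many homogeneous $b_j\in G$ that span $\Lambda$ over $k(\bar z)$. Since $\varphi^\nu$ is surjective on $\Lambda$ and $q^{-1}$-linear, the elements $\varphi^\nu(\bar z^\alpha b_j)$ with $0\le\alpha_i<q$ also span. By \eqref{eq:degree}, their degrees are at most $\sum w(z_i)-A(w)+O(1/q)$. The set of degrees occurring in $G$ is discrete, so the claim follows for $q\gg0$.
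\end{proof}

\begin{setup}\label{setup}
With $X$ as above, let $\fa=(f_1,\dots,f_n)$ be an ideal such that $\fa\cO_{X,x}$ is $\fm_x$-primary and $\lct_x(X,\fa)>0$. Then $A(w)>0$ for all $w\in\cV$. For a valuation $u$ on $\Lambda_w$, we set
\[
u(\fa)=\min\{u(\bar f_i):w(f_i)=w(\fa)\}.
\]
When applying Lemma \ref{lem:move}, we always include in $S$ the $f_i$ and algebra generators of $R$ lying in $\fm_x$. For small $t$ we then have $w_t\in\cV$ and $w_t(\fa)=w(\fa)+t\,u(\fa)$.

The \textsl{complexity} $\cx(w)$ is the least value of $\max_iw(z_i)$ over all $w$-independent $n$-tuples $z$ in $R$. If $h$ is a $w$-independent $r$-tuple in $R$ with $r<n$, we set
\[
D(h,w)=\min\{w(Q):Q\in R\text{ and }(h,Q)\text{ is $w$-independent}\}.
\]
\end{setup}

We work in Setup \ref{setup} until the end of \S\ref{sect:complexity}.

\subsection{Bounded fibers and directions of small slope}

\begin{lemma}\label{lem:fiber}
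Let $w\in\cV$, and let $h$ be a $w$-independent $r$-tuple in $R$ with $r<n$. Suppose $D,K>0$ satisfy
\[
w(h_i)<D\le D(h,w),\qquad\cx(w)\le KD.
\]
Let $F$ be the algebraic closure of $k(\bar h)$ in $\Lambda$, and set $V_\tau=F\cdot G_{\le\tau D}$. Then $F\subseteq\Lambda$, with the form $\bar\omega$, is a filtered extension of size $N$ for some $N=N(n,e,K)\ge K$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:generation}, $G_{\le nKD}$ generates the field $\Lambda$. Hence there is an adapted tuple $g$ in $R$ with $w(g_i)\le nKD$. The element $J=dg/\omega\in R$ has value $\sum w(g_i)-A(w)\le n^2KD$, and $\bar\omega=d\bar g/\bar J$. This gives conditions $(a)$ and $(c)$ of Definition \ref{def:filtered}.

For $(b)$, let $W=G_{<D}$. This space lies in $F$ and contains $1$ and the $\bar h_i$. It therefore defines a nondegenerate projective variety of dimension $r$, whose degree is at least $\dim W-r\ge\dim W/(r+1)$. As $j\to\infty$, the span $W^j$ of $j$-fold products thus satisfies
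\[
\dim_kW^j\ge\bigl(1+o(1)\bigr)\frac{\dim W}{(r+1)!}\,j^r.
\]
The ideal $I=\{f\in\cO_{X,x}:w(f)\ge D\}$ has colength $\dim W$. Lech's inequality \cite[Theorem 3]{Lec60} says that its multiplicity is at most $n!\,e\dim W$. Hence
\[
\dim_FV_j\cdot\dim_kW^j\le\dim_kG_{\le2jD}\le\dim_k\cO_{X,x}/I^{2j+1}\le\bigl(1+o(1)\bigr)\,e\dim W\,(2j)^n.
\]
We conclude that $\limsup\tau^{r-n}\dim_FV_\tau\le2^n(r+1)!\,e$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $w\in\cV$, and let $h$ be a $w$-independent $r$-tuple in $R$ with $r<n$.
\begin{enumerate}[label=$(\roman*)$]
\item There is a real valuation $u$ on $\Lambda$, trivial on $k(\bar h)$, such that
\[
A(u)\le\sum_iw(h_i)-A(w),\qquad u(\bar f)\ge-w(f)\ \text{ for all nonzero }f\in R.
\]
\item Assume the hypotheses of Lemma \ref{lem:fiber}, and let $Q\in R$ be such that $(h,Q)$ is $w$-independent. Then we can also arrange that $u(\bar Q)<-D/B$, where $B>0$ depends only on $n$, $e$, and $K$.
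\end{enumerate}
\end{lemma}

\begin{proof}
Set $\alpha=\sum w(h_i)-A(w)$ and $\alpha'=(1-1/p)\alpha$. For a nonzero element $f$ of the ring $V=k(\bar h)\cdot G$, let $\deg f\ge0$ be the least $\tau$ with $f\in k(\bar h)\cdot G_{\le\tau}$. Set $\deg0=-\infty$. Since $k(\bar h)=\bigoplus_{0\le\beta_i<p}k(\bar h)^p\,\bar h^\beta$, formula \eqref{eq:degree} shows that $\varphi$ preserves $V$ and that $d=\deg$ satisfies
\begin{equation}\label{eq:closed}
d(\varphi f)\le\frac{d(f)}p+\alpha'\qquad\text{for all }f\in V.
\end{equation}
By a \textsl{seminorm} we mean a function $d\colon V\to[-\infty,\infty)$ such that $\exp d$ is a non-Archimedean ring seminorm and $d(1)=0$. It is \textsl{homogeneous} if $d(f^j)=j\,d(f)$ for all $j\ge1$. The function $\sigma(f)=\lim_j\deg(f^j)/j$ is a homogeneous seminorm with $\sigma\le\deg$.

\step{1}{The seminorm $\sigma$ satisfies \eqref{eq:closed}.}
Fix $f\ne0$ and $\tau>\sigma(f)$. For $b\in V$, set $\rho(b)=\sup_{j\ge0}\,(\deg(bf^j)-j\tau)<\infty$. Then $\deg b\le\rho(b)$, $\rho(bf)\le\rho(b)+\tau$, and $\rho(b^p)\le p\,\rho(b)$. Moreover $\rho$ satisfies \eqref{eq:closed}, because $\varphi(b)f^j=\varphi(bf^{pj})$. It follows that
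\[
\rho\bigl(b\,\varphi(f)\bigr)=\rho\bigl(\varphi(b^pf)\bigr)\le\rho(b)+\tau/p+\alpha'.
\]
Iterating from $b=1$ gives $\sigma(\varphi f)\le\tau/p+\alpha'$.

\step{2}{For each nonzero $f_0\in V$, there is a multiplicative seminorm $d\le\sigma$ that satisfies \eqref{eq:closed} and has $d(f_0)=\sigma(f_0)$.}
If $d$ is a homogeneous seminorm and $d(f)>-\infty$, then
\[
d_f(b)=\lim_j\,\bigl(d(bf^j)-j\,d(f)\bigr)
\]
is a homogeneous seminorm with $d_f\le d$ and $d_f(bf)=d_f(b)+d(f)$. If $d$ satisfies \eqref{eq:closed}, so does $d_f$, again because $\varphi(b)f^j=\varphi(bf^{pj})$.

Consider the homogeneous seminorms $d\le\sigma$ that satisfy \eqref{eq:closed} and $d(bf_0)=d(b)+\sigma(f_0)$ for all $b$. This set contains $\sigma_{f_0}$, and it is stable under $d\mapsto d_f$ and under infima of chains. By Zorn's lemma it has a minimal element $d$. Then $d_f=d$ whenever $d(f)>-\infty$, so $d$ is multiplicative.

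\step{3}{Proof of $(i)$.}
Choose a finitely generated $k$-subalgebra $G'\subseteq G$ with fraction field $\Lambda$. Choose $0\ne b\in G'$ such that $G'[1/b]$ is smooth and its canonical module is generated by $\bar\omega$. Apply Step 2 to any nonzero multiple $f_0$ of $b$.

The prime ideal $\mathfrak q=\{d=-\infty\}$ is $\varphi$-stable and does not contain $b$. Thus $\mathfrak qV[1/b]\cap G'[1/b]$ is a proper $\varphi$-stable ideal. Frobenius is flat on $G'[1/b]$, and $\varphi^\nu$ generates its $q^{-1}$-linear endomorphisms. So this ideal lies in all Frobenius powers of a maximal ideal, and is zero. Since $G'$ has fraction field $\Lambda$, we get $\mathfrak q=0$.

Hence $u=-d$ extends to a real valuation on $\Lambda$. It satisfies $u\ge-\deg$ on $V$, so it is trivial on $k(\bar h)$. After clearing denominators by $p$-th powers, \eqref{eq:closed} holds on all of $\Lambda$. For any $p$-basis $g$ of $\Lambda$, the element $\dlog g/\bar\omega$ is fixed by $\varphi$. Thus \eqref{eq:closed} gives $u(\bar\omega/\dlog g)\le\alpha$, and so $A(u)\le\alpha$.

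\step{4}{Proof of $(ii)$.}
Let $s=n-r$. Complete $\bar Q$ to a transcendence basis of $\Lambda/F$ by elements $y_2,\dots,y_s\in G_{\le KD}$. View $\Lambda$ as a function field in one variable over $F(y_2,\dots,y_s)$, and let $l_0$ be the degree of the polar divisor of $b$. Take $f_0=b\bar Q^l$ with $l>l_0$. The polar divisor of $f_0^j$ has degree at least $j(l-l_0)$, so \eqref{eq:index} gives
\[
j(l-l_0)\le B_0\deg(f_0^j)/D,\qquad B_0=s!\,NK^{s-1}.
\]
Thus $\sigma(f_0)\ge(l-l_0)D/B_0$. The valuation from Step 3 satisfies
\[
-l\,u(\bar Q)=\sigma(f_0)+u(b)\ge(l-l_0)D/B_0-\deg b.
\]
For $l\gg0$, this gives $u(\bar Q)<-D/(2B_0)$.
\end{proof}

\subsection{Limits of valuations}
Fix a nonprincipal ultrafilter on the positive integers. We write $[t_j]$ for the class of a real sequence in the ultrapower ${}^*\RR$. The next lemma extracts from a sequence of valuations both a limit and a direction of approach.

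\begin{lemma}\label{lem:limit}
Let $w_j\in\cV$ be defined over extensions $k_j$ of a fixed field $k$. Suppose that $\cx(w_j)\le B$ and that $w_j(\fa)$ is bounded away from $0$. Then there are $w_*\in\cV$, defined over an extension of $k$, and an Abhyankar valuation $u_*$ on $\Lambda_{w_*}$ with infinitesimal values in ${}^*\RR$, such that:
\begin{enumerate}[label=$(\roman*)$]
\item $w_*(f)+u_*(\bar f)=[w_j(f)]$ for all nonzero $f\in R\otimes k$.
\item $A(w_*)+A(u_*)\le[A(w_j)]$.
\item Any tuple in $R\otimes k$ that is $w_j$-independent for all $j$ can be completed, by regular functions of $w_*$-value at most $B$, to a $w_*$-independent $n$-tuple whose initial forms are $u_*$-independent. In particular, $\cx(w_*)\le B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k^*$ be the ultraproduct of the $k_j$. The ring $R\otimes k^*$ embeds in the ultraproduct of the $R\otimes k_j$, so $w^*=[w_j]$ defines a valuation on its fraction field $L$.

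Choose $w_j$-independent $n$-tuples with values at most $B$. Since $\fa\cO_{X,x}$ is $\fm_x$-primary, $w_j(\fm_x)$ is bounded away from $0$. We can therefore change these tuples modulo a fixed power of $\fm_x$ without changing their initial forms, and assume they lie in the base changes of one finite-dimensional subspace of $R$. They then define a $w^*$-independent $n$-tuple $z$ in $R\otimes k^*$. Hence $w^*$ is Abhyankar. Its values are rational combinations of the $w^*(z_i)$, so they are finite. By the definition of log discrepancy, $A_\omega(w^*)\le[A(w_j)]$.

Let $w_*$ be the standard part of $w^*$. It is centered at $x$, and $w^*$-independent tuples are $w_*$-independent. Thus $w_*\in\cV$. Define $u_*(\bar f)=w^*(f)-w_*(f)$ on homogeneous elements of $\gr_{w_*}L$, and extend it by taking the minimum over homogeneous components. This is a valuation whose graded ring is $\gr_{w^*}L$, so $\Lambda_{u_*}=\Lambda_{w^*}$. If $g$ is adapted to $w^*$, then $g$ is adapted to $w_*$ by Lemma \ref{lem:adapted}, and $\bar g$ is adapted to $u_*$. Hence $A_\omega(w^*)=A(w_*)+A(u_*)$, which proves $(ii)$. For $(iii)$, complete the given tuple to a $w^*$-independent $n$-tuple using entries of $z$.
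\end{proof}

\section{Valuations of bounded complexity}\label{sect:complexity}

Let $h$ be a $w$-independent tuple in $R$. For $w'\in\cV$ defined over an extension of the ground field of $w$, we write $w'\preceq_hw$ if $h$ is $w'$-independent and
\[
w'(h_i)=w(h_i),\qquad w'(\fa)=w(\fa),\qquad A(w')\le A(w).
\]
This relation is transitive. We prove the following relative form of Theorem \ref{thm:bounded}.

\begin{theorem}\label{thm:relative}
For $0\le r\le n$, there is a constant $C_r=C_r(n,e)\ge1$ with the following property. Let $w\in\cV$, let $h$ be a $w$-independent $r$-tuple in $R$, and let $\mu$ be an upper bound for $w(\fa)$ and the $w(h_i)$. Then there is $w'\preceq_hw$ with $\cx(w')\le C_r\mu$.
\end{theorem}

\begin{proof}
We use descending induction on $r$, starting with $C_n=1$. Let $r<n$. Take $K=2C_{r+1}$, and let $N$, $B$, and $M=M(N)$ be given by Lemma \ref{lem:fiber}, Lemma \ref{lem:descent}, and Proposition \ref{prop:round}. Fix $H>\max\{1,nBM\}$, and set
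\[
D=\inf\{D(h,w'):w'\preceq_hw\}.
\]
If $D<H\mu$, there are $w'\preceq_hw$ and $Q$ such that $(h,Q)$ is $w'$-independent and $w'(Q)<H\mu$. The inductive hypothesis for $(h,Q)$ then proves the theorem with $C_r=HC_{r+1}$.

We assume that $D\ge H\mu$ and derive a contradiction. Note that for any $w'\preceq_hw$, initial forms of degree $w'(\fa)<D$ are algebraic over $k(\bar h)$. Hence $u(\fa)=0$ for every valuation $u$ on $\Lambda_{w'}$ that is trivial on $k(\bar h)$.

\step{1}{Choice of an extremal valuation.}
Choose $w_1\preceq_hw$ and $Q$ such that $(h,Q)$ is $w_1$-independent and $w_1(Q)\le2D$. Let $\cW$ be the class of $w'\preceq_hw_1$ for which $(h,Q)$ is independent, and set
\[
\rho=\inf_{w'\in\cW}w'(Q)\le2D.
\]
Take a minimizing sequence with values at most $2D$. By the inductive hypothesis for $(h,Q)$, we may assume its members have complexity at most $KD$. Lemma \ref{lem:limit} gives $w_2\in\cW$ with $w_2(Q)=\rho$ and $\cx(w_2)\le KD$.

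\step{2}{Construction of a monomial direction of small slope.}
By Lemma \ref{lem:descent} and Proposition \ref{prop:approx}, there is a real Abhyankar valuation $u$ on $\Lambda_{w_2}$, trivial on $k(\bar h)$, with $u(\bar Q)<-D/B$ and $A(u)<n\mu\le nD/H$. After rescaling,
\[
u(\bar Q)=-1,\qquad A(u)<nB/H<1/M.
\]
The tuple $(\bar h,\bar Q)$ is $u$-independent. Apply Lemma \ref{lem:move} with $t=1/j$ for $j\gg0$, and then apply the inductive hypothesis for $(h,Q)$. We obtain valuations $w'_j\in\cV$ for which $(h,Q)$ is independent, which agree with $w_2$ on $h$ and $\fa$, and which satisfy
\[
w'_j(Q)=\rho-1/j,\qquad A(w'_j)\le A(w_2)+A(u)/j,\qquad\cx(w'_j)\le KD.
\]
Let $(w_*,u_*)$ be their limit as in Lemma \ref{lem:limit}, and let $\tau=[1/j]$. Then $w_*\in\cW$, $w_*(Q)=\rho$, and
\[
u_*(\bar h_i)=0,\qquad u_*(\bar Q)=-\tau,\qquad A(w_*)+A(u_*)<A(w_2)+\tau/M.
\]
Lemma \ref{lem:fiber} makes $F\subseteq\Lambda_{w_*}$ a filtered extension of size $N$. By Lemma \ref{lem:limit}$(iii)$, there is a transcendence basis $y\subseteq V_N$ with $y_1=\bar Q$ such that $(\bar h,y)$ is $u_*$-independent. By Lemma \ref{lem:monomial}, we can replace $u_*$ by a rational valuation $u'$ that is monomial in $y$ and has $u'(\bar Q)=-1$. If $A(w_*)=A(w_2)$, we can also ensure that $A(u')<1/M$.

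\step{3}{Conclusion of proof.}
If $A(w_*)=A(w_2)$, then Proposition \ref{prop:round} allows us to assume that $A(u')\le0$. Otherwise $A(w_*)<A(w_2)$. In both cases, $A(w_*)+tA(u')\le A(w_2)$ for small $t>0$. Lemma \ref{lem:move}, applied to $w_*$ and $u'$, now produces a member of $\cW$ whose value on $Q$ is $\rho-t$. This contradicts the definition of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Shrink $X$ and replace $\fa$ by a minimal reduction, which does not change its value at any valuation centered at $x$. We are then in Setup \ref{setup}. By Lemma \ref{lem:lct}, there are $w_j\in\cV$ with $w_j(\fa)=1$ and $A(w_j)\to\lct_x(X,\fa)$. By Theorem \ref{thm:relative} with $r=0$, we may assume $\cx(w_j)\le C_0$. The limit $w_*$ given by Lemma \ref{lem:limit} computes the threshold and has $\cx(w_*)\le C_0$.
\end{proof}

\section{The ascending chain condition}

\subsection{Varieties of bounded multiplicity}

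\begin{proof}[Proof of Theorem \ref{thm:acc}]
A Rees valuation $w$ of $\fm_x$ has an independent $n$-tuple whose entries have value $w(\fm_x)$. Lemma \ref{lem:generation} therefore shows that $\cT(n,e)\subseteq[0,n]$.

\step{1}{It suffices to show the following. If $c_j\le1$ are thresholds of ideals as in Setup \ref{setup} and $c_j\to c>0$, then $c\in\QQ$ and $c_j\ge c$ for infinitely many $j$.}
By Lemma \ref{lem:lct}, we have $\lct_x(X,\fa)=\inf_d\lct_x(X,\fa+\fm_x^d)$. Hence the thresholds of $\fm_x$-primary ideals are dense in $\cT(n,e)$. Replacing such an ideal by a minimal reduction of its $n$-th power divides the threshold by $n$. The assertion above thus implies that every positive number $c$ in the closure of $\cT(n,e)$ is rational, and that this closure is disjoint from some interval $(c-\delta,c)$. This proves the theorem.

\step{2}{Choice of coordinates.}
Fix $j$, which we omit from most of the notation. By Theorem \ref{thm:bounded}, there is $w_0\in\cV$ with $w_0(\fa)=1$ and $A(w_0)=c_j$. Suppose $i<n$ and that we have constructed $w_i$ and a $w_i$-independent tuple $h_{\le i}=(h_1,\dots,h_i)$. Set
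\[
d_{i+1}=\inf\{D(h_{\le i},w'):w'\preceq_{h_{\le i}}w_i\}.
\]
This number is positive because $\fa\cO_{X,x}$ is $\fm_x$-primary. Choose $w_{i+1}\preceq_{h_{\le i}}w_i$ and $h_{i+1}$ such that $h_{\le i+1}$ is $w_{i+1}$-independent and $w_{i+1}(h_{i+1})\le2d_{i+1}$. All $w_i$ compute the threshold, and Lemma \ref{lem:generation} gives
\[
c_j=A(w_n)\le2(d_1+\dots+d_n).
\]

Now let $j$ vary, and pass to a subsequence along which each $d_i$ converges in $[0,\infty]$. Since $c>0$, there is a least $r<n$ such that $d_{r+1}$ has nonzero limit. Set $h=h_{\le r}$, $w=w_r$, and $\varepsilon_j=\sum_{i\le r}w(h_i)$. Then $\varepsilon_j\to0$, and there is $D\in(0,1]$, independent of $j$, such that
\[
\varepsilon_j<D\le d_{r+1}\qquad\text{for }j\gg0.
\]
Let $N=N(n,e,2C_r/D)$ be as in Lemma \ref{lem:fiber}, and let $M=M(2N)$. These numbers do not depend on $j$.

\step{3}{For $j\gg0$, the interval $[c_j-\varepsilon_j-1/j,\,c_j]$ meets $\frac1M\ZZ$.}
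Choose a rational number $c'>0$ with $c_j-\varepsilon_j-1/j<c'<c_j-\varepsilon_j$. Lemma \ref{lem:descent}$(i)$ gives a real valuation $u$ on $\Lambda_w$, trivial on $k(\bar h)$, with $A(u)\le\varepsilon_j-c_j$ and $u(\fa)\ge-1$. Hence
\[
A(u)<c'u(\fa).
\]
By Proposition \ref{prop:approx}, we may assume that $u$ is Abhyankar while keeping this inequality and triviality on $k(\bar h)$.

Move $w$ in the direction $u$ by Lemma \ref{lem:move}, with $t=1/l$ for $l\gg0$. Apply Theorem \ref{thm:relative} to each resulting valuation, with the tuple $h$ and $\mu=2$. Let $(w_*,u_*)$ be the limit over $l$ given by Lemma \ref{lem:limit}, and let $\tau=[1/l]$. Then $w_*\preceq_hw$, so $A(w_*)=c_j$ and $D(h,w_*)\ge D$. Moreover,
\[
\cx(w_*)\le2C_r,\qquad u_*(\bar h_i)=0,\qquad u_*(\fa)=\tau\,u(\fa),\qquad A(u_*)\le\tau A(u).
\]
By Lemma \ref{lem:fiber}, $F\subseteq\Lambda_{w_*}$ is a filtered extension of size $N$.

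We apply Corollary \ref{cor:round} to the numbers $c'<c_j$ and the initial forms $\bar f_i$ with $w_*(f_i)=1$, which lie in $V_N$. Condition $(a)$ holds by Lemmas \ref{lem:move} and \ref{lem:lct}, because $w_*$ computes the threshold. For condition $(b)$, we have $A(u_*)<c'u_*(\fa)$. By Lemma \ref{lem:limit}$(iii)$ and Lemma \ref{lem:monomial}, we can replace $u_*$ by a valuation that satisfies the same inequality and is monomial in a transcendence basis contained in $V_N$. The corollary now proves the claim.

\step{4}{Conclusion of proof.}
Choose $\gamma_j\in\frac1M\ZZ$ in the interval of Step 3. Then $\gamma_j\to c$, so $\gamma_j=c$ for $j\gg0$. Thus $c$ is rational, and $c_j\ge c$ for all large $j$ in our subsequence.
\end{proof}

\subsection{Local complete intersections}
Denote by $J_m(X,x)$ the scheme of $m$-jets of $X$ based at $x$. Ishii and Reguera showed in arbitrary characteristic that the minimal Mather--Jacobian log discrepancy of an $n$-fold $X$ at $x$ equals $\inf_m\bigl(n(m+1)-\dim J_m(X,x)\bigr)$ \cite{IR17}. On a normal local complete intersection, Mather--Jacobian log discrepancies are the usual ones. If $X$ is also log canonical, we therefore have
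\begin{equation}\label{eq:jets}
\dim J_m(X,x)\le n(m+1)\qquad\text{for all }m.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:lci}]
By Theorem \ref{thm:acc}, it suffices to bound the multiplicity in terms of $n$. Suppose that $(X_j,x_j)$ is a sequence of such singularities, over fields $k_j$, whose multiplicities tend to infinity. By \eqref{eq:jets} with $m=1$, their embedding dimensions are at most $2n$. We may therefore assume that
\[
\hat\cO_{X_j,x_j}=k_j[[t_1,\dots,t_N]]/(f_{j,1},\dots,f_{j,N-n})
\]
for a fixed $N$. Taking ultraproducts of coefficients gives power series $f_1,\dots,f_{N-n}$ over an algebraically closed field $k^*$. Let $Z=\Spec k^*[[t]]/(f)$.

Suppose $\dim Z=n$. Then there are linear forms $\ell_1,\dots,\ell_n$ and an integer $d$ with $(t)^d\subseteq(f,\ell)+(t)^{d+1}$. This is a first-order condition on finitely many coefficients, so it holds for infinitely many $j$. By Nakayama's lemma, it bounds the multiplicity of $X_j$ by the colength of $(t)^d$, a contradiction.

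Thus $\dim Z\ge n+1$. Taylor expansion of the $f_i$ defines a family of jet schemes over $Z$, which is a cone over $Z$. By the Jacobian criterion on the reduced scheme, its fiber over the generic point of a component of maximal dimension has dimension at least $(n+1)m$. By semicontinuity, the same holds over the closed point. This condition is again first-order in finitely many coefficients, so $\dim J_m(X_j,x_j)\ge(n+1)m$ for infinitely many $j$. For $m=n+1$, this contradicts \eqref{eq:jets}.
\end{proof}

\end{document}
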